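# Hydrodynamic large deviations of driven lattice gases without attractiveness

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study exclusion processes on $\mathbb Z$ with nearest-neighbor jumps and positive, finite-range jump rates that preserve the Bernoulli measures. When the flux is strictly convex or strictly concave, we prove the full large deviation principle under hyperbolic scaling, with the Jensen–Varadhan rate function. The processes need not be attractive or integrable. The lower bound comes from gluing two independent copies of the system along a weak shock.

## 1. Introduction

Under hyperbolic scaling, a driven lattice gas is expected to follow the entropy solution of a scalar conservation law. Jensen [Jen00] and Varadhan [Var04] proposed that any other weak solution has probability about $e^{-N\mathcal I}$, where $\mathcal I$ is the positive part of its entropy production. For the Totally Asymmetric Simple Exclusion Process (TASEP) they proved the upper bound, and the lower bound around a class of solutions later enlarged in [Vil08]. Quastel and Tsai [QT21] obtained the full Large Deviation Principle (LDP) for the TASEP, with a rate function defined by relaxing $\mathcal I$ over elementary solutions. For stochastic conservation laws, see [Mar10, BBMN10].

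The functional $\mathcal I$ involves only the flux and the equilibrium entropy, so it should govern a much wider class of models. The published arguments, however, use special features. One is the determinantal formula behind [QT21]. Another is attractiveness, the existence of an order-preserving coupling. This matters already for the law of large numbers. The relative entropy method [Yau91] stops at the first shock, and the works that go further use attractiveness [Rez91, BGRS06, SSS26] or add a stirring whose rate diverges with $N$ [FT04, FN06]. Arbitrarily small changes of the jump rates can destroy attractiveness.

We prove the LDP at fixed jump rates, without either feature, from arbitrary deterministic initial conditions. The rate function is $\mathcal I$ itself, with no relaxation.

Our starting point is the picture in [QT21]. A deviation issued from a wedge is found by running the equation backward in time, and it costs a static random-walk entropy. General deviations are built from envelopes of such wedge solutions with the Hopf–Lax solution. Estimates that are uniform in the initial condition are then chained in time.

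The main difficulty here is that uniformity. Time reversal shows that *some* configurations near a given profile produce an antishock at the right cost, but we need this for *all* of them. We obtain it by forming the envelope at the microscopic level. One height function starts from the given configuration and evolves freely. A second, independent one is a time-reversed process issued from a wedge. Their minimum obeys the correct rules except where the two cross, and a crossing costs order one per unit of microscopic time. We let the slopes differ by a small $\delta$ there and resample the minimum near the crossing. The configuration then no longer reveals where the crossing is, and the cost drops to $O(\delta)$.

Several other ideas are borrowed. The upper bound uses a local balance of microscopic entropy, as in [Jen00, Var04, Kos01], together with the one-block estimate [GPV88] and Tartar's relation [Tar79]. Lemma 2.3(b) is the single-entropy criterion of [Pan94], proved as in [DOW04]. Mixtures of product shock measures appear in [BS02]. The blow-up in Section 6 is in the spirit of [Vas01]. Concentration of entropy production on curves was proved in [Mar22] under a bound on all entropies, and [DDV24] describes upper-tail deviations through costs paid along curves.

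**Outline.** Section 2 states the results, including the key intermediate Antishock Theorem. Section 3 proves the upper bound and local equilibrium. Sections 4–5 prove Antishock Theorem. Section 6 deduces the general lower bound.

## 2. Overview and results

### 2.1. The lattice gas and its entropy

Encode $\eta\in\{0,1\}^{\mathbb Z}$ by a **height function** $\mathsf h:\mathbb Z\to\mathbb Z$ with $\mathsf h(x)-\mathsf h(x-1)=\eta_x$. Exchanging $\eta_x$ and $\eta_{x+1}$ lowers $\mathsf h(x)$ by $\eta_x-\eta_{x+1}$ and changes no other height. We call this the **flip** at $x$, denote the result by $\mathsf h^x$, and write $\nabla_xF=F(\mathsf h^x)-F(\mathsf h)$. The process has generator $\sum_xc_x\nabla_x$, where $c_x$ is the translate of a function $c_0(\eta_{-r+1},\dots,\eta_r)$.

**Assumption 2.1.**

(a) $c_0>0$ when $\eta_0\ne\eta_1$, and $c_0=0$ otherwise.

(b) $c_x(\mathsf h^x)-c_x(\mathsf h)=G_{x+1}-G_x$, where $G_x$ is the translate of a function $G_0(\eta_{-r+1},\dots,\eta_{r-1})$.

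(c) The **flux** $f(u):=\mathbb E_u[c_0(\eta_0-\eta_1)]$ is strictly convex on $[0,1]$. Here $\mathbb E_u$ is the Bernoulli($u$) product expectation.

Condition (b) is the usual condition for invariance of the Bernoulli measures. A strictly concave flux reduces to (c) by reflecting space.

**Example 2.2.** Take rates of Katz–Lebowitz–Spohn type [KLS84],
$$c_0=\big(p_+\eta_0(1-\eta_1)+p_-\eta_1(1-\eta_0)\big)\big(1+b(1-\eta_{-1}-\eta_2)\big),$$
with $0<p_+<p_-$ and $0<|b|\le\frac13$. Assumption 2.1 holds, with $f=(p_+-p_-)u(1-u)(1+b(1-2u))$. To see that the process is not attractive, start from a lone particle at $0$. If $b>0$, adding a particle at $-1$ makes site $1$ fill more slowly. If $b<0$, adding one at $2$ makes site $0$ empty faster.

Set $\hat G(u):=\mathbb E_u[G_0]$ and
$$s(u):=u\log u+(1-u)\log(1-u),\qquad q(u):=s'(u)f(u)-\hat G(u).$$
Both are continuous on $[0,1]$, since $f$ is a polynomial that vanishes at $0$ and $1$. By (b), for local $F$,
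$$\mathbb E_u[c_0\nabla_0F]=\mathbb E_u[F(G_1-G_0)].\tag{2.1}$$
Taking $F=\sum_{|y|\le2r}y\eta_y$ gives $f=\sum_y\mathrm{Cov}_u(G_0,\eta_y)=u(1-u)\hat G'$. Hence $q'=s'f'$. For $u_-<u_+$ put
$$\sigma:=\frac{f(u_+)-f(u_-)}{u_+-u_-},\qquad\Sigma:=q(u_+)-q(u_-)-\sigma\,(s(u_+)-s(u_-)).$$
Then
$$(u_+-u_-)\Sigma=\frac12\int_{u_-}^{u_+}\!\!\int_{u_-}^{u_+}(s'(u)-s'(u'))(f'(u)-f'(u'))\,du\,du'>0.\tag{2.2}$$

### 2.2. Weak solutions and the Hopf–Lax evolution

Let $\mathsf{Lip}$ be the set of functions $\mathbb R\to\mathbb R$ with slopes in $[0,1]$, with the metric $\mathrm{dist}(g,g'):=\sum_n2^{-n}(1\wedge\sup_{[-n,n]}|g-g'|)$. For paths in $\mathsf{Lip}$, $\mathrm{dist}$ denotes the supremum over time. Set $\mathsf h_N(t,x):=N^{-1}\mathsf h(Nt,Nx)$, interpolated linearly in $x$. Probabilities of non-measurable sets of paths are outer probabilities.

A **weak solution** is a Lipschitz $h(t,x)$ with $u:=\partial_xh\in[0,1]$ and $\partial_th+f(u)=0$ almost everywhere. Its **entropy production** is $\mathfrak m_h:=\partial_ts(u)+\partial_xq(u)$. For open $\mathcal O$ set
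$$\mathfrak m_h^+(\mathcal O):=\sup\{\langle\mathfrak m_h,\varphi\rangle:\varphi\in C_c^\infty(\mathcal O),\ 0\le\varphi\le1\}.$$
When this is finite, $\mathfrak m_h$ is a Radon measure on $\mathcal O$ and $\mathfrak m_h^+$ is its positive part. For a path on $[0,T]$, the **Jensen–Varadhan functional** is
$$\mathcal I(h):=\mathfrak m_h^+((0,T)\times\mathbb R)\ \text{ for weak solutions},\qquad\mathcal I(h):=\infty\ \text{ otherwise}.$$

Let $V:=\max|f'|$ and
$$p(t,x):=\max_{u\in[0,1]}(ux-f(u)t),\qquad\mathrm{HL}_tg(x):=\min_y\{g(y)+p(t,x-y)\}.$$
The function $p$ is subadditive and nondecreasing in $t$, and $p(0,x)=x_+$ is the **wedge**. For $t>0$ it is $C^1$, with $\nabla p(t,f'(u)t)=(-f(u),u)$. By mollification and Jensen's inequality, a weak solution on a strip satisfies
$$h(z)\le h(z')+p(z-z')\quad\text{whenever }z'\text{ is earlier than }z=(t,x).\tag{2.3}$$
Call a segment $[z',z]$ **calibrated** if its velocity lies in $[f'(0),f'(1)]$ and (2.3) is an equality. Its subsegments are then calibrated too. Call $z$ **regular** if it is the later end of a nontrivial calibrated segment. The Hopf–Lax evolution is a weak solution that is regular at all positive times.

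**Lemma 2.3.**

(a) For a weak solution on $[t_0,t_1]\times\mathbb R$, every point is the later end of a calibrated segment, possibly trivial, whose earlier end is non-regular or lies at time $t_0$.

(b) If $\mathfrak m_h^+(\mathcal O)=0$, then every point of $\mathcal O$ is regular.

(c) Suppose weak solutions $h_n$ converge locally uniformly to $h$, with $\mathfrak m_{h_n}^+(\mathcal O)\le I<\infty$. Then $h$ is a weak solution on $\mathcal O$, $\partial_xh_n\to\partial_xh$ in $L^1_{\rm loc}$, and $\mathfrak m_h^+(\mathcal O)\le I$.

In particular, the sets $\{h:h(0)=g,\ \mathcal I(h)\le I\}$ are compact, and $\mathcal I(h)=0$ forces $h(t)=\mathrm{HL}_th(0)$.

Construct the process from independent Poisson clocks of rate $\bar c:=\max c_0$, one per site, with uniform marks. Influence travels only along **chains** of successive rings at sites at most $r$ apart.

**Lemma 2.4.**

(a) For each $M$ there is a speed $V_M$ such that a chain from a given site covers a distance $V_MNt$ within time $Nt$ with probability $O(e^{-MNt})$.

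(b) Let $\mathcal K$ be the set of paths that are $2\bar c$-Lipschitz in time. For each $\varepsilon>0$, $\mathbb P[\mathrm{dist}(\mathsf h_N,\mathcal K)>\varepsilon]\le e^{-c(\varepsilon)N^2}$ for large $N$, uniformly in the initial condition.

Both lemmas are proved in Appendix A.

### 2.3. The cost of an antishock

For a path $h$ on $[t_0,t_1]$, let $\mathcal J(h)\in[0,\infty]$ be the least constant such that
$$\liminf_{N\to\infty}\tfrac1N\log\mathbb P[\mathrm{dist}(\mathsf h_N,h)<\varepsilon]\ge-\mathcal J(h)$$
for every $\varepsilon>0$ and *every* sequence of initial conditions $\mathsf h_N(t_0)\to h(t_0)$. By a diagonal argument, this bound holds up to an arbitrarily small loss uniformly over initial conditions near $h(t_0)$. The Markov property then shows that $\mathcal J$ is subadditive under concatenation in time. It is also lower semicontinuous among paths with the same initial value.

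For $u_-<u_+$, the **antishock** and the **wedge solution** with states $u_\pm$ are
$$a(t,x):=\max_{u\in\{u_-,u_+\}}(ux-f(u)t),\qquad w(t,x):=\max_{u\in[0,1]\setminus(u_-,u_+)}(ux-f(u)t).$$
We have $w=a$ for $f'(u_-)t\le x\le f'(u_+)t$, and $w=p$ elsewhere. Both are weak solutions, regular off the ray $x=\sigma t$. Their entropy production is $\Sigma\,dt$ on that ray.

**Antishock Theorem.** If $0<u_-<u_+<1$, then $\mathcal J(a|_{[0,\tau]})\le\tau\Sigma$ for every $\tau>0$.

### 2.4. Elementary solutions

The following adapts the construction of [QT21]. Take $g\in\mathsf{Lip}$, finitely many points $y_i$ more than $2V\tau$ apart, and wedge solutions $w_i$ with states in $(0,1)$. We call
$$h_\star(t,x):=\mathrm{HL}_tg(x)\wedge\min_i\{g(y_i)+w_i(t,x-y_i)\},\qquad t\in[0,\tau],\tag{2.4}$$
a **layer**, with **price** $\tau\sum_i\Sigma_i$. An **elementary solution** is a concatenation of finitely many layers, and its price is the sum of theirs.

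**Proposition 2.5.** For an elementary solution, $\mathcal J(h_\star)$ is at most its price.

**Proposition 2.6.** If $\mathcal I(h)<\infty$, there are elementary solutions that start from $h(0)$, converge to $h$, and have prices at most $\mathcal I(h)+o(1)$.

### 2.5. The main result

**Main Theorem.** Let Assumption 2.1 hold. Fix $T<\infty$ and $g\in\mathsf{Lip}$, and take deterministic initial conditions $\mathsf h_N(0)\to g$. Set $\mathcal I_g(h):=\mathcal I(h)$ if $h(0)=g$, and $\mathcal I_g(h):=\infty$ otherwise. Then $\mathcal I_g$ has compact level sets. For closed $\mathcal F$ and open $\mathcal O$ in $D([0,T],\mathsf{Lip})$ with the uniform metric,
$$\limsup_{N\to\infty}\tfrac1N\log\mathbb P[\mathsf h_N\in\mathcal F]\le-\inf_{\mathcal F}\mathcal I_g,\qquad\liminf_{N\to\infty}\tfrac1N\log\mathbb P[\mathsf h_N\in\mathcal O]\ge-\inf_{\mathcal O}\mathcal I_g.$$

## 3. Entropy analysis: local equilibrium and the upper bound

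### 3.1. Evolutions and their costs

The **confined process** makes only the flips at $|x|\le BN$. It is an irreducible chain on the finite set of height functions with prescribed values for $|x|>BN$. By Lemma 2.4(a), given $A$ and $M$, it agrees with the original process on $[0,NT]\times[-AN,AN]$ up to probability $O(e^{-MN})$ once $B$ is large.

An **evolution** on this set consists of probability measures $\mu_t$, absolutely continuous in $t\in[0,NT]$ and strictly positive for $0<t<NT$, together with flows $J_t(\mathsf h,x)\ge0$ such that $\frac d{dt}\mu_t[F]=\sum_{\mathsf h,x}J_t\nabla_xF$. Set
$$J^0:=\mu_t(\mathsf h)c_x(\mathsf h),\qquad J^*:=\mu_t(\mathsf h^x)c_x(\mathsf h),\qquad\Lambda(j|j_0):=j\log(j/j_0)-j+j_0.$$
The **forward and backward costs** are $\mathcal C:=\sum\Lambda(J|J^0)$ and $\mathcal C^*:=\sum\Lambda(J|J^*)$. The function $\Lambda$ is convex and homogeneous, hence subadditive, and
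$$jy\le\Lambda(j|j_0)+j_0(e^y-1).\tag{3.1}$$
Let $H_t:=\sum\mu_t\log\mu_t\in[-CN,0]$. Since $\dot H=\sum J\log(J^*/J^0)$,
$$\mathcal C=\mathcal C^*+\dot H-\mu_t\Big[\sum_{|x|\le BN}(G_{x+1}-G_x)\Big].\tag{3.2}$$
The last sum telescopes. Thus $\int\mathcal C\,dt=O(N)$ implies $\int\mathcal C^*dt=O(N)$.

**Proposition 3.1.** Let $A<B$. Consider evolutions with $\int\mathcal C\,dt\le N(I+o(1))$. Suppose that for each $t$, the rescaled height under $\mu_{Nt}$ converges in probability to $h(t)$, uniformly on $[-A,A]$, where $h$ is Lipschitz.

(a) The function $h$ is a weak solution on $\mathcal O:=(0,T)\times(-A,A)$, and $\mathfrak m_h^+(\mathcal O)\le I$.

(b) Suppose $\partial_xh=\alpha$ near a compact $\mathcal R\subset[0,T]\times(-A,A)$, and fix $\ell$. Let $\epsilon^L_{t,x}$ be the $\mu_t$-mean total variation distance between the Bernoulli($\alpha$) law and the conditional law of $(\eta_{x+1},\dots,\eta_{x+\ell})$ given the heights outside $(x,x+\ell+L)$. Then
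$$\lim_{L\to\infty}\limsup_{N\to\infty}N^{-2}\int dt\sum_{x:(t,x)\in N\mathcal R}\epsilon_{t,x}^L=0.$$
The same holds with $(x-L,x+\ell)$ in place of $(x,x+\ell+L)$.

### 3.2. Proof of Proposition 3.1

Write $\langle\!\langle F_x\rangle\!\rangle:=N^{-2}\int dt\sum_{|x|\le AN}\mu_t[F_x]$. Let $\mathcal F_x$ be generated by the heights at sites $\le x$, and set $\mathfrak s_x:=\log\mu_t(\eta_x|\mathcal F_{x-1})$. Note that $\mu_t[e^{|\mathfrak s_x|/2}]\le2$.

**Step 1: comparing the flows.** Let $Y_x:=1+\sum_{|y-x|\le r}|\mathfrak s_y|$, which has a bounded exponential moment. Apply (3.1) with $y=\pm N^{-1/2}Y_x$, choosing the sign of $J-J^0$ or of $J-J^*$. This gives
$$N^{-2}\int dt\sum_{\mathsf h,x}\big(|J-J^0|\,Y_x(\mathsf h)+|J-J^*|\,Y_x(\mathsf h^x)\big)\le CN^{-1/2}.\tag{3.3}$$

**Step 2: local equilibrium.** Let $L=L(N)\to\infty$ be any sequence with $L\le\log\log N$. Take an interval of $O(L)$ sites near $x$. Let $\tilde\mu$ be obtained from $\mu_t$ by making the heights in this interval uniform given the others. These heights are connected by flips, so $\|\mu_t-\tilde\mu\|_1\le e^{CL}\sum|J^0-J^*|$, summed over the flips in the interval. By (3.3), this tends to zero on average in $(t,x)$.

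Under $\tilde\mu$ the increments are a sample without replacement. Put $u_x:=(\mathsf h(x+L)-\mathsf h(x))/L$, and let $u'_x$ be the mean of $\eta_{x-L+1},\dots,\eta_{x-1}$. Use the interval $(x-L,x+L)$. Given $\mathcal F_{x-1}$ and the outside heights, the $\tilde\mu$-mean of $\eta_x$ is the mean of the remaining increments. This mean and $u_x$ are both within $CL^{-1/2}$ of $u'_x$ in $L^1(\tilde\mu)$. By Jensen's inequality, so is $\tilde\mu(\eta_x=1|\mathcal F_{x-1})$. The quantity $\mu[|\mu(\eta_x=1|\mathcal F_{x-1})-u'_x|]$ is Lipschitz in $\mu$ for $\|\cdot\|_1$. Therefore
$$\big\langle\!\big\langle\,|\mu_t(\eta_x=1|\mathcal F_{x-1})-u_x|\,\big\rangle\!\big\rangle\to0.$$

Along a subsequence, the distribution of $(t/N,x/N,u_x)$ under $\langle\!\langle\cdot\rangle\!\rangle$ converges to some $dt\,dx\,\theta_{t,x}(du)$. Write $\langle\cdot\rangle$ for integration against $\theta_{t,x}$. For continuous $\varphi(t,x)$ and translates $F_x$ of a local function, we obtain
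$$\langle\!\langle\varphi F_x\rangle\!\rangle\to\iint\varphi\,\langle\mathbb E_uF_0\rangle,\qquad\langle\!\langle\varphi F_x\mathfrak s_x\rangle\!\rangle\to\iint\varphi\,\big\langle\mathbb E_u[F_0\,(s'(u)\eta_0+\log(1-u))]\big\rangle.\tag{3.4}$$
For the second limit, first replace $\mathfrak s_x$ by $\mathfrak s_x\vee\log\varepsilon$, at an $L^1$ error of at most $2\varepsilon$. The integrand is extended by continuity to $u=0,1$.

Now $\frac d{dt}\mu_t[\mathsf h(x)]=-\sum_{\mathsf h}J(\mathsf h,x)(\eta_x-\eta_{x+1})$. Hence (3.3)–(3.4) give
$$\partial_xh=\langle u\rangle,\qquad\partial_th=-\langle f\rangle.\tag{3.5}$$

**Step 3: a weighted entropy.** Let $\Psi(t,x,h)\in[0,1]$ be smooth, with bounded derivatives, and vanish for $(t,x)$ outside a compact subset of $\mathcal O$. The weights $\psi_x:=\Psi(t/N,x/N,\mathsf h(x-1)/N)$ are $\mathcal F_{x-1}$-measurable. Consequently $\mu_t[\psi_x\partial_t\mathfrak s_x]=0$, and
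$$\frac d{dt}\mu_t\Big[\sum_x\psi_x\mathfrak s_x\Big]=\mu_t\Big[\sum_x\dot\psi_x\mathfrak s_x\Big]+\sum_{\mathsf h,y}J(\mathsf h,y)\big(X_y+N^{-1}\nabla_y\Theta_y\big).\tag{3.6}$$
Here, with $B_y:=\{y-r+1,\dots,y+r\}$ and $Z_y:=\sum_{x\in B_y}\nabla_y\mathfrak s_x$,
$$X_y:=\psi_{y-r+1}Z_y+\sum_{x>y+r}\psi_x\nabla_y\mathfrak s_x,\qquad\Theta_y:=N\sum_{x\in B_y}(\psi_x-\psi_{y-r+1})\mathfrak s_x.$$

For $x>y+r$, the ratio $e^{\nabla_y\mathfrak s_x}$ has conditional mean one given $\mathcal F_{x-1}$. Its power $\psi_x\in[0,1]$ thus has conditional mean at most one. Integrate out these sites from right to left, and use $e^{\psi Z}-1\le\psi(e^Z-1)$. This yields
$$\mu_t[c_y(e^{X_y}-1)]\le\mu_t[\psi_{y-r+1}c_y(e^{Z_y}-1)]=\mu_t[\psi_{y-r+1}(G_{y+1}-G_y)].$$
The equality holds because $e^{Z_y}$ is the ratio of the $\mathcal F_{y+r}$-marginal at $\mathsf h^y$ and at $\mathsf h$. By (3.1) and summation by parts,
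$$\sum JX_y\le\mathcal C-\sum_y\mu_t[(\psi_{y-r+1}-\psi_{y-r})G_y].$$

Next, $|\Theta_y|\le CY_y$. By (3.3) we may replace $\sum J\nabla_y\Theta_y$ with
$$\sum\big(J^*\Theta_y(\mathsf h^y)-J^0\Theta_y(\mathsf h)\big)=\sum_y\mu_t[\Theta_y(G_{y+1}-G_y)].$$
We have $N(\psi_{x+1}-\psi_x)=\Psi_x+\eta_x\Psi_h+O(1/N)$, so (3.4) applies to every term. To evaluate the last one, substitute $\mathfrak s_x=s'(u)\eta_x+\log(1-u)$. Since flips preserve $\sum_{x<x'}\eta_x\eta_{x'}$ on $B_y$, the substitution gives
$$\nabla_y\Theta_y=(\eta_y-\eta_{y+1})\big(s'\Psi_x-\Psi_h\log(1-u)\big).$$
By (2.1), the limiting integrand is $s'f(\Psi_x+u\Psi_h)-sf\Psi_h$. Integrating (3.6) in time, we arrive at
$$-\iint\big\langle s\,(\Psi_t-f\Psi_h)+q\,(\Psi_x+u\Psi_h)\big\rangle\le I,\tag{3.7}$$
with the derivatives evaluated at $(t,x,h(t,x))$.

**Step 4: conclusion.** Lemma A.1 turns (3.5) and (3.7) into (a), and shows that $\theta_{t,x}$ is the point mass at $\partial_xh$. Hence $u_x\to\alpha$ on average over $N\mathcal R$. Symmetrizing on $(x,x+\ell+L)$ or $(x-L,x+\ell)$ as in Step 2 gives (b) along $L=L(N)$. Since that slowly growing sequence was arbitrary, the iterated limit follows. ∎

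### 3.3. Proof of the upper bound

Let $h\in\mathcal K$, and suppose
$$I:=-\lim_{\varepsilon\to0}\limsup_{N\to\infty}\tfrac1N\log\mathbb P[\mathrm{dist}(\mathsf h_N,h)<\varepsilon]<\infty.$$
Then $h(0)=g$. Fix $A$ and take $B$ large. Along a subsequence there are events $E_N$ with $\mathbb P[E_N]\ge e^{-N(I+o(1))}$, on which the rescaled confined process is within $o(1)$ of $h$ on $[0,T]\times[-A,A]$.

The marginals and mean jump intensities under $(1-\frac1N)\mathbb P[\,\cdot\,|E_N]+\frac1N\mathbb P$ form an evolution. For bounded $F(t,\mathsf h,x)$, the variable $\exp(\sum_{\rm flips}F-\int\sum_xc_x(e^F-1)dt)$ has mean one. Jensen's inequality therefore gives
$$\int\sum\big(JF-J^0(e^F-1)\big)dt\le-\log\mathbb P[E_N].$$
Optimizing over $F$ yields $\int\mathcal C\,dt\le N(I+o(1))$. Proposition 3.1(a), with $A\to\infty$, gives $\mathcal I(h)\le I$.

The upper bound in Main Theorem now follows from Lemma 2.4(b), by covering the compact set $\mathcal K\cap\{|h(0,0)-g(0)|\le1\}$ with finitely many balls. ∎

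In particular, $\mathsf h_N(t)\to\mathrm{HL}_tg$ in probability. This law of large numbers holds for every convergent sequence of initial conditions, so it is uniform in the initial condition.

## 4. Gluing analysis: proof of Antishock Theorem

Fix $\varepsilon>0$, $A>V\tau$, and initial conditions $\mathsf h_N(0)\to a(0)$. It suffices to show, for the confined process with $B$ large, that
$$\liminf_{N\to\infty}\tfrac1N\log\mathbb P\big[|\mathsf h_N(\tau)-a(\tau)|<\varepsilon\text{ on }[-A,A]\big]\ge-\tau\Sigma.\tag{4.1}$$
Indeed, each $a(t)$ is a translate of $a(0)$. So (4.1) can be chained along a fine time grid, and Lemma 2.4(b) controls the intermediate times.

We will choose $\delta$ small, then $\ell$ large, then $\kappa$ small. In Sections 4–5, constants $C$ do not depend on these three parameters. We write $\ell^{-\infty}$ for a quantity that decays faster than any power of $\ell$ at fixed $\delta$.

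### 4.1. The two copies

The first copy $\mathsf h^1$ is the confined process. Its forward cost is zero, and on $[-A,A]$ it converges to
$$h^1(t,x):=\max_{u_-\le u\le u_+}(ux-f(u)t).$$
Let $h^2$ be the wedge solution with states $u_--\delta$ and $u_++\delta$, and let $\Sigma_\delta$ be its production rate.

**Lemma 4.1.** For large $B$, there are evolutions on the height functions equal to $x_+$ for $|x|>BN$ that converge to $h^2$ and satisfy $\int_0^{N\tau}\mathcal C\,dt\le N(\tau\Sigma_\delta+o(1))$.

*Proof.* Let $\mu_{N\tau}$ be uniform on the height functions that equal $x_+$ for $|x|\ge VN\tau+1$ and, after rescaling, lie within $\varepsilon_N$ of $h^2(\tau)$. If $\varepsilon_N\to0$ slowly, Stirling's formula gives $H_{N\tau}\le N\int s(\partial_xh^2(\tau))dx+o(N)$.

From this law, run the confined process with the adjoint rates $c_x(\mathsf h^x)$, and let $\mu_t$ be its law at time $N\tau-t$. This is an evolution with $J=J^*$, so $\mathcal C^*=0$.

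After the reflection $\mathsf h\mapsto-\mathsf h(-\,\cdot)$, the adjoint process satisfies Assumption 2.1 with flux $f$. The weak solution $-h^2(\tau-t,-x)$ has no positive entropy production. By the law of large numbers, the evolution converges to $h^2$. In particular, a typical sample of $\mu_0$ differs from the step configuration at $o(N)$ sites, so $H_0=o(N)$.

By Lemma 2.4(a), with high probability the left end of the system stays empty and the right end stays full. Now (3.2) gives
$$\frac1N\int\mathcal C\,dt\le\int s(\partial_xh^2(\tau))\,dx+\tau(q(1)-q(0))+o(1).$$
The main term is the total entropy production of $h^2$, namely $\tau\Sigma_\delta$. ∎

Let $\mathsf h^2$ be a sample of this evolution, raised by an integer $k$ that is uniform in $[\kappa N,2\kappa N]$. The two copies and $k$ are independent. Only their joint law at fixed times will be used. The random level ensures the following.

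**(U)** Given $\mathsf h^1$ and $\mathsf h^2-k$, a difference $\mathsf h^1(x)-\mathsf h^2(y)$ takes any given value with probability at most $2/(\kappa N)$.

Set $\mathsf m:=\mathsf h^1\wedge\mathsf h^2$. Call $x$ a **contact** if $|\mathsf h^1(x)-\mathsf h^2(x)|\le r$. Since $\mathsf h^2(x)\ge k+x_+$, for large $N$ we have $\mathsf h^1<\mathsf h^2$ at time $0$, and also for $|x|>BN$ at all times.

The function $h^1-h^2$ has slope at least $\delta$ to the left of the antishock of $h^2$, and at most $-\delta$ to its right. It vanishes on two rays. Set
$$\mathcal R:=\{(t,x):t\le\tau,\ \kappa/2\le h^1-h^2\le3\kappa\}.$$
Each time slice of $\mathcal R$ consists of at most two intervals, of total length at most $C\kappa/\delta$. For $t\ge t_0:=C_\delta\kappa$, the set $\mathcal R$ has one component along each ray, and both slopes are constant near each component. There we write $\mathsf h^{\rm L}$ for the copy that is lower to the left of the crossing, $\mathsf h^{\rm R}$ for the other, and $\alpha,\beta$ for their densities. The two **types** are
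$$(\mathsf h^{\rm L},\mathsf h^{\rm R},\alpha,\beta)=(\mathsf h^1,\mathsf h^2,u_-,u_--\delta)\quad\text{and}\quad(\mathsf h^2,\mathsf h^1,u_++\delta,u_+).$$
In both, $\alpha-\beta=\delta$.

At each time, outside an event of probability $o(1)$ that does not involve $k$, we have $|\mathsf h^1-\mathsf h^2|\ge\kappa N/4$ off $N\mathcal R$. For $|x|>AN$, this follows from the slope constraint, which gives $\mathsf h^1\le x_++o(N)$ there.

### 4.2. Resampling near the crossings

Tile $[-BN,BN]$, up to leftovers at its ends, by **boxes**: translates of $W:=\{0,\dots,\ell\}$ by multiples of $\ell$. Put $W^\circ:=\{r,\dots,\ell-r\}$. The rate of a flip in $W^\circ$ depends only on the heights in $W$. We identify a path on $W$ with its increments $\zeta\in\{0,1\}^\ell$. Set
$$I_i:=[\beta\ell+i\ell^{3/4},\ \alpha\ell-i\ell^{3/4}],\qquad i=1,2,3.$$
For $3r<y\le\ell-3r$, let $\nu_y$ be the product measure with density $\alpha$ at sites $\le y$ and density $\beta$ at sites $>y$.

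A type **occurs** in the box if $\mathsf h^{\rm L}<\mathsf h^{\rm R}$ at $3r$ and $\mathsf h^{\rm L}>\mathsf h^{\rm R}$ at $\ell-3r$. If neither type occurs, leave $\mathsf m$ unchanged. Otherwise set
$$\chi:=1\ \text{ if }\ \mathsf m(\ell-3r)-\mathsf m(3r)\in I_2,\qquad\chi:=\ell^{-7}\ \text{ if not}.$$
With probability $\chi$, resample $\mathsf m$ from $\sum_y\nu_y$, conditioned on the first $3r$ increments, the last $3r$ increments, and the total. The rule depends only on the two copies at $3r$ and $\ell-3r$, and changes only the heights between these sites. Denote this kernel by $K$, and let $\mathbf K$ apply it independently in all boxes.

Take $M>\tau\Sigma+1$. Let $\Phi(t,\mathsf h)$ be the logarithm of the conditional expectation of $\exp(-MN\mathbf 1\{\text{the event in (4.1) fails}\})$, given that the confined process equals $\mathsf h$ at time $t$. Then
$$\partial_t\Phi=-\sum_x\mathsf H_x\Phi,\qquad\mathsf H_xF:=c_x(e^{\nabla_xF}-1).$$
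Set $U(t):=\mathbb E[\mathbf K\Phi(t)]$, with the expectation over the two copies at time $t$. Then $U(0)=\Phi(0,\mathsf h^1(0))$. Since $h^1\wedge h^2\to a$ as $\delta\to0$, we have $U(N\tau)=o(N)$ for small $\delta$ and $\kappa$. So (4.1) follows once we show that
$$\limsup_{N\to\infty}\frac1N\int_0^{N\tau}\dot U\,dt\le\tau\Sigma_\delta+C\delta\tag{4.2}$$
for large $\ell$ and small $\kappa$.

### 4.3. Reduction to a single box

The derivative $\dot U$ is a sum over sites $x$. The term at $x$ consists of the flows of the two copies at $x$ times the resulting increments of $\mathbf K\Phi$, minus $\mathbb E[\mathbf K\mathsf H_x\Phi]$.

Call a box **active** if $|\mathsf h^1(0)-\mathsf h^2(0)|\le2\ell$. An inactive box has no contacts and no resampling, and flips in $W^\circ$ preserve activity.

Suppose $x$ is not in the set $W^\circ$ of an active box. A flip at $x$ then commutes with resampling, and resampling does not change $c_x$. If $x$ is not a contact, only the lower copy moves $\mathsf m$, and its rate function equals $c_x(\mathsf m)$. By (3.1), all such terms add up to at most the forward cost of $\mathsf h^2$. If $x$ is a contact, apply (3.1) to each copy with reference rate $c_x(\mathsf m)/2$. Positive rates are comparable, so
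$$\text{a contact contributes at most }C\times(\text{its probability}+\text{its terms in the forward costs}).\tag{4.3}$$

For an active box, let $\omega$ be the pair of paths on $W$, modulo a common vertical shift. A flip $\mathsf f$ of one copy at a site of $W^\circ$ leads from $\omega$ to $\omega^{\mathsf f}$ and has rate $c_{\mathsf f}$. For a measure $\rho$ on these pairs and a flow $j$, define
$$\mathcal Q(\rho,j):=\sup_{v:\{0,1\}^\ell\to\mathbb R}\Big\{\sum_{\omega,\mathsf f}j\,\big(Kv(\omega^{\mathsf f})-Kv(\omega)\big)-\rho\Big[K\sum_{x\in W^\circ}\mathsf H_xv\Big]\Big\},$$
$$\mathcal E(\rho,j):=\sum_{\omega,\mathsf f}\big(\Lambda(j|\rho(\omega)c_{\mathsf f})+\Lambda(j|\rho(\omega^{\mathsf f})c_{\mathsf f})\big).$$

A **context** is an event that is invariant under flips in $W^\circ$, on which the box is active, and on which both $\mathsf m$ outside $(0,\ell)$ and the resampling rules of the other boxes are fixed. Let $(\rho,j)$ be the law and flow of $\omega$ on a context, without normalization. The flips in $W^\circ$ contribute at most $\mathcal Q(\rho,j)$ to $\dot U$ on that context. To see this, let $v$ be the average of $\Phi$ over the resampling of the other boxes, and use the convexity of $\mathsf H_x$. We are free to partition the event of activity into contexts as we like.

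Given a type, let $\rho_n$ be the law under which $\mathsf h^{\rm L}(0)=0$, $\mathsf h^{\rm R}(\ell)=n$, and the two paths have independent Bernoulli increments with densities $\alpha$ and $\beta$. Write $\|\cdot\|$ for the $\ell^1$ norm.

**Proposition 4.2.** For small $\delta$ and sufficiently large $\ell$:

(a) $\mathcal Q\le\ell^5(\|\rho\|+\mathcal E)$.

(b) If $\rho$ is carried by a flip-invariant set on which $\chi=1$ never occurs, then $\mathcal Q\le C\rho[\#\text{contacts}]+\ell^{-1}\|\rho\|+C\mathcal E$.

(c) Let $n\in I_1$, and let $\rho$ be carried by $\{\mathsf m(\ell)-\mathsf m(0)=n\}$. For every $a_0\ge0$,
$$\mathcal Q\le a_0\gamma_n+\ell^{26}\big(\|\rho-a_0\rho_n\|+\mathcal E\big),$$
where $\gamma_n=C\delta$ for $n\in I_3$ and $\gamma_n=\ell^{1/8}$ otherwise.

The proof is in Section 5.

### 4.4. Summing over boxes

By (U) and the subadditivity of $\Lambda$, all the terms $\mathcal E$, together with the cost terms in (4.3), add up to $O(1/N)$ times the forward and backward costs of the two copies. Their time integral is $O(1)$, so we drop them.

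Off $N\mathcal R$, each box is active, and each site is a contact, with probability $o(1/N)$. These contribute $o(N)$ to $\int\dot U$. At each time, at most $C\kappa N/(\delta\ell)$ boxes meet $N\mathcal R$. By (U) and Proposition 4.2(a), the times before $Nt_0$ contribute at most $C_{\delta,\ell}\kappa N$.

Consider a box that meets $N\mathcal R$ at a later time, with the type of its component. Put $n:=\mathsf h^{\rm R}(\ell)-\mathsf h^{\rm L}(0)$, and let $L$ be a multiple of $\ell$. Let $\mathcal T$ be the event that
$$|\mathsf h^{\rm L}(x)-\mathsf h^{\rm L}(0)-\alpha x|\ \vee\ |\mathsf h^{\rm R}(x)-\mathsf h^{\rm R}(0)-\beta x|\le\ell^{2/3}+\tfrac\delta4\,\mathrm{dist}(x,W)\quad\text{for }-L\le x\le\ell+L.$$
Under the Bernoulli laws it fails with probability $\ell^{-\infty}$, uniformly in $L$. Write $\epsilon$ for a quantity whose average over these times and boxes vanishes as $N\to\infty$ and then $L\to\infty$. Proposition 3.1(b) applies to both copies and gives $\mathbb P[\mathcal T^c]\le\ell^{-\infty}+\epsilon$. On $\mathcal T$,
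$$\big|\mathsf h^{\rm L}(x)-\mathsf h^{\rm R}(x)-(\beta\ell+\delta x-n)\big|\le3\ell^{2/3}+\tfrac\delta2\,\mathrm{dist}(x,W).\tag{4.4}$$
We now list the contributions of the box to $\dot U$, each multiplied by $\kappa N$. The sites outside $W^\circ$ give at most $C$, by (4.3) and (U).

**Case 1: $n\notin I_1$.** Use the contexts that fix both copies off $W^\circ$. If $\mathsf h^{\rm L}-\mathsf h^{\rm R}$ increases by more than $6r$ from $0$ to $\ell$, the other type cannot occur, and Proposition 4.2(b) applies. Otherwise $\mathcal T$ fails, and we use part (a). By (4.4), on $\mathcal T$ every contact in the box lies within $2\ell^{3/4}/\delta$ of its ends. By (U), the total is at most
$$C\ell^{3/4}/\delta+\ell^{-\infty}+\epsilon.$$

**Case 2: $n\in I_1$.** Let $\mathcal G$ be the event that $\mathsf h^{\rm L}<\mathsf h^{\rm R}$ on $[-L,0]$ and $\mathsf h^{\rm L}>\mathsf h^{\rm R}$ on $[\ell,\ell+L]$. By (4.4), $\mathcal T$ implies $\mathcal G$. Hence part (a) bounds the contribution of $\mathcal G^c$ by $\ell^{-\infty}+\epsilon$.

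Let $\mathfrak o$ record $\mathsf h^{\rm L}$ outside $(0,\ell+L)$ and $\mathsf h^{\rm R}$ outside $(-L,\ell)$. Each value of $\mathfrak o$ determines $n$, and its intersection with $\mathcal G$ is a context. Given $\mathfrak o$, the two copies are independent. By Proposition 3.1(b) and (U),
$$\kappa N\sum_{\mathfrak o:\,n\in I_1}\big\|\rho_{\mathfrak o\cap\mathcal G}-\mathbb P[\mathfrak o]\rho_n\big\|\le\ell^{-\infty}+\epsilon.$$
Proposition 4.2(c) therefore bounds the total by
$$2\sum_{n\in I_1}\gamma_n+\ell^{-\infty}+\epsilon\le C\delta^2\ell+C\ell^{7/8}+\epsilon.$$

Multiply these bounds by $C/(\delta\ell)$, integrate in time, and add the forward cost from Lemma 4.1. The left side of (4.2) is then at most
$$\tau\Sigma_\delta+C\delta+C_\delta\ell^{-1/8}+C_{\delta,\ell}\kappa.$$
This proves (4.2). Sending $\delta\to0$ proves Antishock Theorem. ∎

## 5. Gluing analysis: a single box

Here we prove Proposition 4.2. We may assume $\mathcal E<\infty$.

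### 5.1. Parts (a) and (b)

Fix $v$ and put $\Gamma:=K\sum_xc_xe^{\nabla_xv}$, so that $K\sum_x\mathsf H_xv\ge\Gamma-C\ell$. The kernel $K(\omega,\cdot)$ charges $\mathsf m$, and it gives mass at least $e^{-C\ell}$ to each path that it charges. Any two charged paths are joined by at most $\ell^2$ flips through charged paths.

Let $X(\omega)\ge0$ be the largest value of $v(\zeta')-v(\zeta)$, where $\zeta$ is charged and $\zeta'$ is either charged or a flip of $\zeta$. The preceding facts give
$$X\le\ell^2\big(C\ell+\log(1+\ell^{-5}\Gamma)\big),\qquad Kv(\omega^{\mathsf f})-Kv(\omega)\le2X(\omega)+X(\omega^{\mathsf f}).$$
Apply (3.1) with $j_0=\rho(\omega)c_{\mathsf f}$ and with $j_0=\rho(\omega^{\mathsf f})c_{\mathsf f}$. The flow term in $\mathcal Q$ is at most $C\ell^4(\|\rho\|+\mathcal E)+C\ell^{-2}\rho[\Gamma]$. This proves (a).

For (b), write $Kv=(1-2\ell^{-7})v(\mathsf m)+2\ell^{-7}K'v$, where $K'$ resamples with probability $\frac12$ whenever a type occurs. The expression defining $\mathcal Q$ is linear in the kernel. Bound the first part as in (4.3), and the second as in (a). ∎

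### 5.2. Part (c)

By (a) and homogeneity, we may assume $a_0=1$ and $\|\rho-\rho_n\|+\mathcal E\le\ell^{-20}$. Since $\Lambda(j|j_0)\ge(\sqrt j-\sqrt{j_0})^2$, this gives $\|j-\rho_nc\|\le\ell^{-9}$.

Only paths with total $n$ matter, so set $v=0$ on all others. Adding to $v$ a function of the heights outside $W^\circ$ changes nothing. So we may assume that $v$ has minimum zero for each choice of those heights. From now on $\nu_y$ is restricted to total $n$, without normalization, and $\bar\nu:=\delta\sum_y\nu_y$.

**Step 1: a signed count of crossings.** Put $\Delta:=\mathsf h^{\rm L}-\mathsf h^{\rm R}$. Let $\vartheta(i)$ equal $0$, $\alpha$, $1$ for $i<0$, $i=0$, $i>0$, respectively. For $3r<y\le\ell-3r$, let $\zeta^{(y)}$ follow $\mathsf h^{\rm L}$ up to $y-1$ and $\mathsf h^{\rm R}$ from $y$ on. Define
$$b_y:=\vartheta(\Delta(y))-\vartheta(\Delta(y-1)),\qquad SF:=\sum_yb_yF(\zeta^{(y)}).$$

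Under $\rho_n$, condition on $\zeta^{(y)}$, and let $i$ be its increment at $y$. Then $\Delta(y)=\eta^{\rm L}_y-i$ and $\Delta(y-1)=\eta^{\rm R}_y-i$, where $\eta_y^{\rm L}$ and $\eta_y^{\rm R}$ keep their Bernoulli laws. Thus $b_y=0$ unless $i\in\{0,1\}$. Its conditional mean is $\delta(1-\alpha)$ for $i=0$ and $\delta\alpha$ for $i=1$. Therefore
$$\rho_n[SF]=\bar\nu[F],\qquad\rho_n\big[|b_yF(\zeta^{(y)})|\big]\le C\nu_y[|F|].\tag{5.1}$$
In particular $\|\bar\nu\|\le1$, because $\sum_yb_y\le1$.

Let $\ell_0:=\lfloor\ell^{1/100}\rfloor$. Call $\omega$ **clean** if some interval $Z\subset[5r,\ell-5r]$ of at most $\ell_0$ sites contains all contacts, with $\Delta<0$ to its left and $\Delta>0$ to its right. Under $\rho_n$, the increments of $\Delta$ are independent with mean $\delta$. Also $\Delta(0)$ and $\Delta(\ell)$ have means $\beta\ell-n$ and $\alpha\ell-n$. Since $n\in I_1$, Hoeffding's inequality shows that $\omega$ is clean up to probability $\ell^{-\infty}$.

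Let $\mathsf e$ consist of the first $3r$ increments of $\mathsf h^{\rm L}$ and the last $3r$ increments of $\mathsf h^{\rm R}$. These are the outer increments of every $\zeta^{(y)}$. For clean $\omega$ we have $\sum_yb_y=1$ and
$$KF=\chi(\mathsf e)\,\bar\nu[F|\mathsf e]+(1-\chi(\mathsf e))F(\mathsf m).\tag{5.2}$$
By (5.1), the laws of $\mathsf e$ under $\rho_n$ and $\bar\nu$ differ by $\ell^{-\infty}$. Each value of $\mathsf e$ has probability at least $1/C$. It follows that
$$\rho K\ge\tfrac12\chi_0\bar\nu,\qquad\chi_0:=1\text{ if }n\in I_3,\quad\chi_0:=\ell^{-7}\text{ otherwise}.\tag{5.3}$$

**Step 2: controlling oscillations.** Let $\phi(y):=e^y-1-y$ and $\mathcal D:=\bar\nu[\sum_{x\in W^\circ}c_x\phi(\nabla_xv)]$. Let $O_y^d(\zeta)$ be the oscillation of $v$ over the paths that differ from $\zeta$ only at sites of $W^\circ$ within distance $d$ of $y$.

Such a class has at most $e^{Cd}$ paths, whose $\nu_y$-weights agree up to a factor $e^{Cd}$. It contains a flip with $\nabla_xv\ge O_y^d/(Cd^2)$. Hence $\sum_y\nu_y[\phi(O_y^d/Cd^2)]\le e^{Cd}\delta^{-1}\mathcal D$. Use $y\le C\log(1/\varepsilon')+\varepsilon'\phi(y)$ with $\varepsilon'=e^{-C'd}\ell^{-10}$ and $C'$ large. This gives the first of the bounds
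$$\sum_y\nu_y[O_y^{\ell_0}]\le C\delta^{-1}\ell_0^3+\ell^{-9}\mathcal D,\qquad\max v\le C\ell^3+\ell^{-9}\mathcal D.\tag{5.4}$$
The second follows in the same way, because $\bar\nu\ge e^{-C\ell}$ at every path with total $n$.

Write $\approx$ for equality up to $\ell^{-8}\max v$. Let $\mathcal A:=\sum_{x\in W^\circ}c_x\nabla_x$ act on paths, and let $\mathcal A_2$ be the sum of its actions on the two copies. By (5.3), the expression defining $\mathcal Q$ is at most $\mathcal L-\frac12\chi_0\mathcal D$, where
$$\mathcal L\approx\rho_n[\mathcal A_2Kv-K\mathcal Av].$$

**Step 3: summation by parts.** Put $\partial G:=G_{\ell-r+1}-G_r$. Every flip in $W^\circ$ preserves $\rho_n$. So Assumption 2.1(b) gives $\rho_n[\mathcal A_2F]=\rho_n[F(\partial G(\mathsf h^{\rm L})+\partial G(\mathsf h^{\rm R}))]$.

Suppose $F$ depends only on $\mathsf h^{\rm L}|_{[0,\ell-3r]}$ and $\mathsf h^{\rm R}|_{[3r,\ell]}$. Averaging over the remaining increments gives
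$$\rho_n[\mathcal A_2F]=\rho_n\big[F\,\big(\partial G(\mathsf e)+\hat G(\alpha)-\hat G(\beta)\big)\big].\tag{5.5}$$
This applies to $F=\chi\bar\nu[v|\mathsf e]$, to $F=\chi Sv$, and to $F=Sv$. Together with (5.1), it lets us replace $\bar\nu[\,\cdot\,|\mathsf e]$ by $S$ in (5.2) when computing $\mathcal L$. With $S'F:=F(\mathsf m)-SF$, we obtain $\mathcal L\approx\mathcal L_1+\mathcal L_2$, where
$$\mathcal L_1:=\bar\nu\big[v\,(\partial G+\hat G(\alpha)-\hat G(\beta))-\mathcal Av\big],\qquad\mathcal L_2:=\rho_n\big[\mathcal A_2((1-\chi)S'v)-(1-\chi)S'\mathcal Av\big].$$

**Step 4: the term $\mathcal L_2$.** This term vanishes for $n\in I_3$. In general, take a clean $\omega$. Let $O$ be the oscillation of $v$ over the paths that equal $\mathsf m$ off $Z$. Every $\zeta^{(y)}$ with $b_y\ne0$ is such a path, and this remains true after one flip in $Z$. So the sites of $Z$ contribute at most $C\ell_0^2O$ to the integrand.

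At a site $x\notin Z$, a flip of the upper copy has no effect. A flip of the lower copy preserves every $b_y$. It flips $\mathsf m$ and every $\zeta^{(y)}$ with $b_y\neq0$, and all these paths have the same rate $c_x$. The two terms in $\mathcal L_2$ therefore cancel unless $\chi$ changes. That happens only for $x\in\{3r,\ell-3r\}$, and leaves at most $C|S'v(\omega^{\mathsf f})|$.

For clean pairs, $|S'v|\le C\ell_0O$ and $O\le\sum_y|b_y|O_y^{\ell_0}(\zeta^{(y)})$. Flip invariance of $\rho_n$ and (5.1) now give
$$\mathcal L_2\le C\ell_0^2\sum_y\nu_y[O_y^{\ell_0}]+\ell^{-\infty}\max v.\tag{5.6}$$

**Step 5: the term $\mathcal L_1$.** Only the flip at $y$ fails to preserve $\nu_y$, and it changes the weight by a factor $1+O(\delta)$. Hence
$$\nu_y\big[v\,(\partial G+\hat G(\alpha)-\hat G(\beta))-\mathcal Av\big]=\nu_y[vR_y].$$
Here $R_y$ is the translate of a function of the $2r$ increments in $B_y=\{y-r+1,\dots,y+r\}$, and $|R_y|\le C\delta$. The same identity holds for the unrestricted product measure. Taking $v\equiv1$ there shows that $R_y$ has mean zero.

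Let $P(\xi)$ be the unrestricted mean of $R_y\,\xi^{\sum_{x\in B_y}\zeta_x}$. Since $P(1)=0$, we can write $P=\delta(\xi-1)\tilde P$, where $\tilde P$ has degree at most $2r-1$ and coefficients bounded by $C$. Choose a bounded signed measure $\lambda$ on $\{0,1\}^{2r-1}$ whose particle number has generating function $\tilde P$. Let $\lambda_y$ be the signed measure that is Bernoulli($\alpha$) at sites $\le y-r$, equals $\lambda$ on the next $2r-1$ sites, and is Bernoulli($\beta$) afterward.

Outside $B_y$, both $\lambda_y$ and $\lambda_{y+1}$ are the product measure defining $\nu_y$. Inside $B_y$, the difference $\lambda_{y+1}-\lambda_y$ has generating function
$$\big((1-\alpha+\alpha\xi)-(1-\beta+\beta\xi)\big)\tilde P=P.$$
Thus, on paths with total $n$, the signed measure $R_y\nu_y-(\lambda_{y+1}-\lambda_y)$ gives zero mass to each class of rearrangements of $B_y$. Its absolute value is at most $C\nu_y$.

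Now sum over $y$. The terms $\lambda_y[v]$ telescope. The two end terms are at most $\ell^{-\infty}\max v$, because $n\in I_1$ is far from both $\alpha\ell$ and $\beta\ell$. We conclude that
$$\mathcal L_1\le C\delta\sum_y\nu_y[O_y^r]+\ell^{-\infty}\max v.\tag{5.7}$$

**Step 6: conclusion.** For any $n\in I_1$, the bounds (5.4), (5.6), and (5.7) give $\mathcal L-\frac12\chi_0\mathcal D\le C\delta^{-1}\ell_0^5\le\ell^{1/8}$.

For $n\in I_3$, put $\pi_x:=\sum_{|y-x|\le r}\nu_y\big/\sum_y\nu_y$, a function of the path. Since $\nu_{y+1}/\nu_y=1+O(\delta)$ and $\ell\gg1/\delta$, we have $\pi_x\le C\delta$. Also $\sum_x\pi_x\le2r+1$. Bound each oscillation $O^r_y$ by the sum of the positive increments in its class. Using $\phi(y)\ge y_+^2/2$, we get
$$C\delta\sum_y\nu_y[O_y^r]\le C\bar\nu\Big[\sum_x\pi_x(\nabla_xv)_+\Big]\le\tfrac14\mathcal D+C\bar\nu\Big[\sum_x\pi_x^2\Big]\le\tfrac14\mathcal D+C\delta.$$
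Here $\chi_0=1$ and $\mathcal L_2=0$, so $\mathcal Q\le C\delta$. ∎

## 6. Macroscopic analysis: from antishocks to all weak solutions

### 6.1. Blocking

**Lemma 6.1.** For any $g\in\mathsf{Lip}$ and $y_1,\dots,y_n$, the path $\mathrm{HL}_tg(x)\wedge\min_i\{g(y_i)+(x-y_i)_+\}$ on $[0,\tau]$ has $\mathcal J\le\bar cn\tau$.

*Proof.* Condition on the clocks at the sites $\lfloor Ny_i\rfloor$ being silent. This has probability at least $e^{-\bar cnN\tau}$. By the upper bound, the conditioned process concentrates near a compact level set of $\mathcal I_g$. Its limit points are weak solutions that are constant on the lines $x=y_i$.

Take a point off these lines. By Lemma 2.4(a), its height is, with high probability, determined by slightly earlier heights and by unconditioned clocks. The law of large numbers shows that all such points are regular. Lemma 2.3(a) and (2.3) identify the limit, because $p(t,x)\ge x_+$. ∎

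### 6.2. Proof of Proposition 2.5

By subadditivity it suffices to treat one layer (2.4). By lower semicontinuity, we may add a small $\kappa>0$ to each $g(y_i)$. Denote the resulting path by $h$. Set
$$\gamma_i(t):=y_i+\sigma_it,\qquad l_i(t):=g(y_i)+\kappa+a_i(t,\sigma_it),\qquad d_i(t):=\mathrm{HL}_tg(\gamma_i(t))-l_i(t).$$
Choose $\kappa$ so that the zero sets of the $d_i$ are null. This excludes only countably many values.

We have $h\le l_i$ on $\gamma_i$. Every non-regular point at a positive time lies on some $\gamma_i$ and has $d_i\ge0$, so that $h=l_i$ there. Near a point of $\gamma_i$ with $d_i>0$, the path $h$ is a translate of $a_i$. Cover the zeros of the $d_i$ by finitely many intervals of arbitrarily small total length, and cut the rest of $[0,\tau]$ into short intervals.

**Step 1: on any interval $[t_0,t_1]$, $\mathcal J\le C(t_1-t_0)$.** Build a path $h'$ from $h(t_0)$ by applying Lemma 6.1 in steps of length $\theta$. In the step starting at time $t$, block at $\gamma_i(t)$ if and only if $h'(t,\gamma_i(t))\ge l_i(t)$.

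Each new wedge has its tip on or above the graph of $h$. So (2.3) and induction give $h'\ge h-C\theta$.

In a blocked step, $h'$ increases along $\gamma_i$ by at most $(\sigma_i)_+\theta$. This is at most the increase of $l_i$, by concavity of $u\mapsto u\sigma_i-f(u)$. Hence $h'\le l_i+C\theta$ on $\gamma_i$. Lemma 2.3(a) for $h$ and (2.3) for $h'$ now give $h'\le h+C\theta$. Send $\theta\to0$.

**Step 2: on a short interval free of zeros, $\mathcal J\le I:=(t_1-t_0)\sum_{i:d_i>0}\Sigma_i$.** For each index in the sum, $h$ is an antishock on a rectangle $[t_0,t_1]\times D_i$. We can take the intervals $D_i$ disjoint, centered at $\gamma_i(t_0)$, and longer than any prescribed multiple of $t_1-t_0$. Let $D_i'$ be the middle half of $D_i$.

Let $E_i$ be the event that no chain from the ends of $D_i$ reaches $D'_i$, and that $|\mathsf h_N-h|\le\varepsilon$ on $[t_0,t_1]\times D_i'$. It depends only on the initial heights and the clocks in $D_i$. Thus the $E_i$ are independent. To estimate $\mathbb P[E_i]$, we may extend the initial condition outside $D_i$ by the antishock profile. Antishock Theorem and Lemma 2.4(a) give $\mathbb P[\bigcap_iE_i]\ge e^{-N(I+o(1))}$.

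Suppose $h'$ starts from $h(t_0)$, equals $h$ on the smaller rectangles, and has $\mathcal I(h')\le I$. The antishocks use up all of its positive production. By Lemma 2.3(b), $h'$ is regular off them, and Lemma 2.3(a) gives $h'=h$.

Fix $\varepsilon_0>0$. By compactness of level sets, for small $\varepsilon$ the infimum of $\mathcal I_{h(t_0)}$ exceeds $I$ on the closed set of paths that are within $\varepsilon$ of $h$ on the smaller rectangles and at distance at least $\varepsilon_0$ from $h$. By the upper bound, this set is negligible compared with $\bigcap_iE_i$. This proves Step 2.

Summing over the intervals proves the proposition. ∎

### 6.3. The structure of paths with finite rate

Let $\mathcal I(h)<\infty$. Let $\mathcal S$ be the set of $z\in(0,T)\times\mathbb R$ with $\limsup_{\varrho\to0}\mathfrak m_h^+(B_\varrho(z))/\varrho>0$. We use the following standard facts [Mat95, Chapters 6, 15, 18].

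- The set where a Radon measure has positive upper $1$-density has $\sigma$-finite length $\mathcal H^1$. The density vanishes $\mathcal H^1$-a.e. on any Borel set of measure zero.
- A Borel set of $\sigma$-finite length is the union of a part covered by countably many $C^1$ curves and a purely unrectifiable part.
- (Besicovitch) The purely unrectifiable part has a null projection in almost every direction.

Write $\mathcal S=\mathcal S'\cup\mathcal S''$ accordingly. A **blow-up** at $z$ is a subsequential limit of $(h(z+\varrho\,\cdot)-h(z))/\varrho$ as $\varrho\to0$.

**Lemma 6.2.** At $\mathcal H^1$-a.e. $z\in\mathcal S'$, the blow-up is unique and is an antishock whose line is tangent to $\mathcal S'$. Moreover $\mathfrak m_h^+\ge\Sigma\,dt$ on $\mathcal S'$, with $\Sigma$ evaluated at the states of that antishock.

*Proof.* Let $\Gamma$ be one of the curves. For $\mathcal H^1$-a.e. $z\in\mathcal S\cap\Gamma$, the restriction $h|_\Gamma$ is differentiable at $z$, and $|\mathfrak m_h|(B_\varrho(z)\setminus\Gamma)=o(\varrho)$. By differentiation of measures on $\Gamma$, the rescaled productions converge to a positive multiple of length on the tangent line. That multiple is the density of $\mathfrak m_h$ at $z$ with respect to $\mathcal H^1|_\Gamma$.

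By Lemma 2.3(c), any blow-up $\bar h$ is a weak solution with this production. It is linear on the tangent line. We claim that it is affine on each of the two open half-planes.

Apply Lemma 2.3(b) to $\bar h$ and to $-\bar h(-\,\cdot)$. Each point $z_0$ of a half-plane then has calibrated segments $[z_1,z_0]$ and $[z_0,z_2]$. Near $z_0$,
$$\bar h(z_2)-p(z_2-\cdot)\le\bar h\le\bar h(z_1)+p(\cdot-z_1),$$
with equality at $z_0$. Since $p$ is $C^1$, the function $\bar h$ is differentiable at $z_0$, its gradient has the form $(-f(u),u)$, and both segments have velocity $f'(u)$. The calibrated line through $z_0$ therefore extends until it leaves the half-plane.

If this line is parallel to the boundary, its velocity determines $u$. Otherwise, at the exit point, one of the two comparisons above shows that $(-f(u),u)$ has the same tangential component as the linear boundary data. By strict convexity, this leaves at most two values of $u$. So $\nabla\bar h$ takes finitely many values. It is then constant, by the intermediate value property of derivatives.

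Two affine solutions joined along a line with positive production form an antishock, by (2.2). Its states are determined by the line and the boundary data. Its production $\Sigma\,dt$ identifies the density of $\mathfrak m_h$. ∎

### 6.4. Proof of Proposition 2.6

By the theorems of Lusin and Egorov, $\mathcal S'$ is, up to an $\mathcal H^1$-null set, a disjoint union of compact sets $K_i$ with the following properties. Each $K_i$ lies on a $C^1$ graph $x=\gamma_i(t)$, $t\in[0,T]$. On $K_i$, the states $u_\pm$ are continuous and the blow-ups converge uniformly. Let $T_i$ be the set of times of $K_i$.

**Step 1: the construction.** Fix $n$, and cut $[0,T]$ into layers $[t_j,t_j+\tau]$ with $\tau$ small. Starting from $h(0)$, build an elementary solution $h^\tau$ as follows. For each $i\le n$ such that $K_i$ meets the layer, use one wedge solution, placed at $\gamma_i(t_j)$. Its states are those of a point of $K_i$ in the layer, moved into $(0,1)$ by $o(1)$. As $\tau\to0$, the price is at most
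$$\sum_{i\le n}\int_{T_i}\Sigma\,dt+o(1)\le\mathcal I(h)+o(1).$$

For each such wedge, uniformly in $t\in[0,\tau]$,
$$\gamma_i(t_j+t)=\gamma_i(t_j)+\sigma t+o(\tau),\qquad h(t_j+t,\gamma_i(t_j+t))=h(t_j,\gamma_i(t_j))+a(t,\sigma t)+o(\tau).$$
Lemma 2.3(a) gives $w(t,x)=\min_{0\le t'\le t}\{a(t',\sigma t')+p(t-t',x-\sigma t')\}$. So (2.3) yields
$$h(t_j+t,x)\le h(t_j,\gamma_i(t_j))+w(t,x-\gamma_i(t_j))+o(\tau).$$
Induction over the layers gives $h^\tau\ge h-o(1)$. Moreover, $h^\tau-h$ increases along $\gamma_i$ by at most $o(\tau)$ across a layer that meets $K_i$, and by at most $C_i\tau$ across any other.

Take subsequential limits as $\tau\to0$ and then $n\to\infty$. The limit $h_\infty$ is Lipschitz, satisfies (2.3), starts from $h(0)$, and obeys $h_\infty\ge h$. For every $i$,
$$\tfrac d{dt}(h_\infty-h)(t,\gamma_i(t))\le0\quad\text{for a.e. }t\in T_i.\tag{6.1}$$
It remains to show that $h_\infty\le h$.

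**Step 2: comparison.** Suppose $h_\infty>h$ at some $(t_*,x_*)$ with $t_*<T$. Consider the triangle $\{t\ge0,\ |x-x_*|\le V(t_*-t)\}$. By Besicovitch's theorem, we can choose $\pi(t,x):=t+bx$ with $|b|V\le\frac12$ so that $\pi(\mathcal S'')$ is null.

Let $D(y)$ be the maximum of $h_\infty-h$ on the part of the triangle where $\pi=y$. This function is Lipschitz. It is zero at the lower end of its domain and positive at the upper end. So $D>0$ and $D'>0$ on a set of positive measure.

Choose $y$ in this set, avoiding the projections of $\mathcal S''$, of $\mathcal S'\setminus\bigcup_iK_i$, and of the points of the $K_i$ where (6.1) fails. Let $z$ be a maximizer for $D(y)$. For some $c>0$, all $|\xi|\le V$, and all small $\varrho$,
$$(h_\infty-h)(z)-(h_\infty-h)(z-\varrho(1,\xi))\ge c\varrho.\tag{6.2}$$

If $z\in\mathcal S$, then $z$ lies in some $K_i$, and (6.2) contradicts (6.1). If $z\notin\mathcal S$, a blow-up at $z$ has no positive production, so the origin is regular for it. Hence, for some $|\xi|\le V$ and along a sequence $\varrho\to0$,
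$$h(z)-h(z-\varrho(1,\xi))=\varrho\,p(1,\xi)+o(\varrho).$$
Together with (2.3) for $h_\infty$, this again contradicts (6.2). ∎

### 6.5. Proof of Main Theorem

The level sets are compact by Lemma 2.3(c), and the upper bound was proved in Section 3.3. If $\mathcal I_g(h)<\infty$, Propositions 2.5–2.6 and the lower semicontinuity of $\mathcal J$ give $\mathcal J(h)\le\mathcal I(h)$. This is the lower bound for every ball around $h$, and hence for every open set. ∎

## Appendix A. Properties of weak solutions and of the dynamics

**Lemma A.1.** Let $h$ be Lipschitz on an open set $\mathcal O$. Let $\theta_{t,x}$ be probability measures on $[0,1]$ that satisfy (3.5), and satisfy (3.7) with $I<\infty$ for all $\Psi$ as in Section 3.2. Then $\theta_{t,x}$ is a.e. the point mass at $\partial_xh$, the function $h$ is a weak solution, and $\mathfrak m_h^+(\mathcal O)\le I$.

*Proof.* Set $\mathcal B(\theta):=\mathrm{Cov}_\theta(q,u)-\mathrm{Cov}_\theta(s,f)$. Write the covariances using two independent samples and apply (2.2). This shows that $\mathcal B\ge0$, with equality only for point masses.

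Let $h_\varepsilon$ be a mollification of $h$, and let $\varphi\in C_c^\infty(\mathcal O)$ take values in $[0,1]$. In (3.7) take
$$\Psi(t,x,y)=\tfrac12\varphi(t,x)\big(1-\sin(M(y-h_\varepsilon(t,x)))\big),$$
and send $\varepsilon\to0$. By (3.5), we get $\frac M2\iint\varphi\,\mathcal B(\theta)\le I+C_\varphi$. Since $M$ is arbitrary, $\mathcal B=0$ almost everywhere. Now (3.5) says that $h$ is a weak solution, and the choice $\Psi=\varphi$ gives the bound on $\mathfrak m_h^+$. ∎

*Proof of Lemma 2.3.* (a) By compactness, among the calibrated segments that end at the given point, one starts earliest. Suppose its starting point were regular and later than $t_0$. The subadditivity of $p$ and (2.3) would then produce one that starts earlier.

(b) Mollification shows that $h$ is a viscosity subsolution. To check the supersolution property, let $h-F$ have a strict local minimum, equal to zero, at $z\in\mathcal O$, with $F$ smooth. Near $z$, put $\varphi_\varepsilon:=(F+\varepsilon-h)_+$. Let $\theta$ be a limit, as $\varepsilon\to0$, of the normalized distribution of $u$ on $\{\varphi_\varepsilon>0\}$.

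The identity $\iint\nabla\varphi_\varepsilon=0$ gives $\nabla F(z)=(-\langle f\rangle,\langle u\rangle)$. The inequality $\langle\mathfrak m_h,\varphi_\varepsilon\rangle\le0$ then gives $\mathcal B(\theta)\le0$. So $\theta$ is a point mass, and $\partial_tF+f(\partial_xF)=0$ at $z$.

Thus $h$ is a viscosity solution on $\mathcal O$. On a backward cone of speed $V$, a Lipschitz viscosity solution is determined by its values on the base [CL83, Section V]. So $h$ is locally given by the Hopf–Lax formula, and every point is regular.

(c) Pass to a subsequence along which $\partial_xh_n$ generates a Young measure $\theta$. It satisfies (3.5). Testing $\mathfrak m_{h_n}$ against the Lipschitz function $\Psi(t,x,h_n(t,x))$ gives (3.7) in the limit. Apply Lemma A.1. ∎

*Proof of Lemma 2.4.* (a) The expected number of chains of $n$ rings from a given site within time $Nt$ is at most $((2r+1)\bar cNt)^n/n!$. Take $n=\lfloor V_MNt/r\rfloor$ with $V_M$ large.

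(b) Cut $[0,T]\times[-A,A]$ into squares of side $\varepsilon'$. Outside an event of probability $e^{-cN^2}$, each square contains at most $\frac32\bar c(\varepsilon'N)^2$ rings. A flip changes $\sum_x\mathsf h(x)$ by one. So within each square, the spatial average of $\mathsf h_N$ varies by at most $2\bar c\varepsilon'$. The slope constraint then gives
$$|\mathsf h_N(t,x)-\mathsf h_N(t',x)|\le2\bar c|t-t'|+C\varepsilon'\qquad\text{for }|x|\le A.$$
The path $\inf_{t'}\{\mathsf h_N(t',x)+2\bar c|t-t'|\}$ lies in $\mathcal K$ and is within $C\varepsilon'$ of $\mathsf h_N$ for $|x|\le A$. Take $A$ large and $\varepsilon'$ small. ∎

## References

[BBMN10] G. Bellettini, L. Bertini, M. Mariani, M. Novaga. Γ-entropy cost for scalar conservation laws. *Arch. Ration. Mech. Anal.* 195, 2010.

[BGRS06] C. Bahadoran, H. Guiol, K. Ravishankar, E. Saada. Euler hydrodynamics of one-dimensional attractive particle systems. *Ann. Probab.* 34, 2006.

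[BS02] V. Belitsky, G. M. Schütz. Diffusion and scattering of shocks in the partially asymmetric simple exclusion process. *Electron. J. Probab.* 7, 2002.

[CL83] M. G. Crandall, P.-L. Lions. Viscosity solutions of Hamilton–Jacobi equations. *Trans. Amer. Math. Soc.* 277, 1983.

[DDV24] S. Das, D. Dauvergne, B. Virág. Upper tail large deviations of the directed landscape. Preprint, 2024.

[DOW04] C. De Lellis, F. Otto, M. Westdickenberg. Minimal entropy conditions for Burgers equation. *Quart. Appl. Math.* 62, 2004.

[FN06] J. Fritz, K. Nagy. On uniqueness of the Euler limit of one-component lattice gas models. *ALEA* 1, 2006.

[FT04] J. Fritz, B. Tóth. Derivation of the Leroux system as the hydrodynamic limit of a two-component lattice gas. *Comm. Math. Phys.* 249, 2004.

[GPV88] M. Z. Guo, G. C. Papanicolaou, S. R. S. Varadhan. Nonlinear diffusion limit for a system with nearest neighbor interactions. *Comm. Math. Phys.* 118, 1988.

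[Jen00] L. Jensen. *Large deviations of the asymmetric simple exclusion process in one dimension.* PhD thesis, New York University, 2000.

[KLS84] S. Katz, J. L. Lebowitz, H. Spohn. Nonequilibrium steady states of stochastic lattice gas models of fast ionic conductors. *J. Stat. Phys.* 34, 1984.

[Kos01] E. Kosygina. The behavior of the specific entropy in the hydrodynamic scaling limit. *Ann. Probab.* 29, 2001.

[Mar10] M. Mariani. Large deviations principles for stochastic scalar conservation laws. *Probab. Theory Related Fields* 147, 2010.

[Mar22] E. Marconi. The rectifiability of the entropy defect measure for Burgers equation. *J. Funct. Anal.* 283, 2022.

[Mat95] P. Mattila. *Geometry of Sets and Measures in Euclidean Spaces.* Cambridge University Press, 1995.

[Pan94] E. Yu. Panov. Uniqueness of the solution of the Cauchy problem for a first order quasilinear equation with one admissible strictly convex entropy. *Math. Notes* 55, 1994.

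[QT21] J. Quastel, L.-C. Tsai. Hydrodynamic large deviations of TASEP. arXiv:2104.04444.

[Rez91] F. Rezakhanlou. Hydrodynamic limit for attractive particle systems on $\mathbb Z^d$. *Comm. Math. Phys.* 140, 1991.

[SSS26] E. Saada, F. Sau, A. Shapira. Hydrodynamic limit of the directed exclusion process. arXiv:2604.08154.

[Tar79] L. Tartar. Compensated compactness and applications to partial differential equations. In *Nonlinear Analysis and Mechanics: Heriot–Watt Symposium IV*, Pitman, 1979.

[Var04] S. R. S. Varadhan. Large deviations for the asymmetric simple exclusion process. *Adv. Stud. Pure Math.* 39, 2004.

[Vas01] A. Vasseur. Strong traces for solutions of multidimensional scalar conservation laws. *Arch. Ration. Mech. Anal.* 160, 2001.

[Vil08] Y. Vilensky. *Large deviation bounds for the totally asymmetric simple exclusion process.* PhD thesis, New York University, 2008.

[Yau91] H.-T. Yau. Relative entropy and hydrodynamics of Ginzburg–Landau models. *Lett. Math. Phys.* 22, 1991.
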